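\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bv}{\mathbf v}
\newcommand{\bu}{\mathbf u}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
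\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Central values for $\GL_2\times\GL_2$ in ring class towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a non-vanishing theorem of Cornut--Vatsal type for the Rankin--Selberg convolution of two Hilbert modular forms, twisted by Hecke characters of dominant weight. It holds along the ring class tower of every prime, whether split, inert or ramified, with no ordinarity assumption. Over $\Q$ it gives a positive proportion of nonzero central values. In weights $(l,l-1,1)$ we show that a single nonzero central value forces a positive proportion of the twisted periods to be nonzero modulo any given large prime.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
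\tableofcontents

\section{Introduction}

The Euler system of Alonso--Castella--Rivero \cite{ACR} controls the Selmer group of an anticyclotomic twist of a Rankin--Selberg convolution once a central $L$-value, or a diagonal class, is known to be nonzero. Its authors ask for a non-vanishing theorem like those of Cornut and Vatsal for a single modular form. This paper proves one for the central values, over any totally real field and along the tower of any prime.

\subsection{Statement of the main results}

Let $F$ be a totally real field with ad\`ele ring $\A$, and let $K/F$ be a CM quadratic extension with character $\eps$. Let $\pi_1,\pi_2$ be the unitary cuspidal representations of $\GL_2(\A)$ attached to two Hilbert newforms. We write $\xi_1,\xi_2$ for their central characters and $(l_v),(m_v)$ for their weights. The $l_v$ are at least $2$ and have a common parity, and likewise the $m_v$. Let $\psi$ be a unitary Hecke character of $K$ with
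\[
\psi|_{\A^\times}\cdot\eps\,\xi_1\xi_2=1,\qquad \psi_v(z)=(z/|z|)^{k_v-1}\quad(v\mid\infty),
\]
for some identifications $K_v\cong\C$.

Fix a prime $\fp$ of $F$. Let $\cX$ be the group of ring class characters of $K$ of $\fp$-power conductor, and let $\fp^{c(\chi)}$ be the conductor of $\chi\in\cX$. We study the central values
\[
L(\chi):=L\bigl(\tfrac12,\pi_1\times\pi_2\times\pi(\psi\chi)\bigr),
\]
where $\pi(\psi\chi)$ is the automorphic induction of $\psi\chi$. For $F=\Q$ these are the values $L(V^{\psi\chi}_{g,h},0)$ of \cite{ACR}.

For a single modular form, non-vanishing in ring class towers was proved by Vatsal \cite{V1}, Cornut \cite{Cor} and Cornut--Vatsal \cite{CV}, and there are versions modulo a prime (\cite{V2}, \cite{Hun}). These works rest on the distribution of CM points. For two forms the period is no longer a sum over CM points. Moment methods are also far out of range: over $\Q$ there are about $p^n$ twists, of conductor about $p^{8n}$. The closest published result we know is that of Jiang--Zhang \cite{JZ}. For a generic cuspidal representation of a quasi-split unitary group in at most four variables, they produce a character with nonzero twisted central value, but they do not confine it to a tower.

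\begin{mainthm}\label{thmA}
Suppose that:
\begin{itemize}
\item[(a)] neither $\pi_1$ nor $\pi_2$ is of CM type;
\item[(b)] $k_v\geq l_v+m_v$ for all $v\mid\infty$;
\item[(c)] at each prime $v\neq\fp$ where one of $K,\psi,\pi_1,\pi_2$ ramifies, one of $\pi_{1,v},\pi_{2,v}$ is a principal series $\pi(\mu,\mu')$ with $(\mu/\mu')^2\neq1$;
\item[(d)] if $\fp$ splits in $K$, then $\pi_2$ is not a twist of $\pi_1$.
\end{itemize}
Then there is a constant $R$ such that for every $n\geq0$ there exists $\chi\in\cX$ with
\[
n\leq c(\chi)\leq n+R\qquad\text{and}\qquad L(\chi)\neq0 .
\]
\end{mainthm}

No local condition is imposed at $\fp$. It may divide $2$ or the discriminant of $K$, and $\pi_{1,\fp},\pi_{2,\fp}$ may be supercuspidal. Condition (c) holds at $v$ as soon as one of the two forms is unramified there with Satake parameters $\alpha\neq\pm\beta$. It forces the local root number at $v$ to be $+1$.

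Now let $F=\Q$ and $\fp=(p)$. We say that a property holds for a \emph{positive proportion} of $\chi\in\cX$ if the proportion of characters with $c(\chi)\leq n$ that satisfy it has positive lower limit as $n\to\infty$.

\begin{mainthm}\label{thmB}
If $F=\Q$ and the hypotheses of Theorem~\ref{thmA} hold, then $L(\chi)\neq0$ for a positive proportion of $\chi\in\cX$.
\end{mainthm}

\begin{remark}
For each of these characters, \cite[Thm.~C]{ACR} shows that the Bloch--Kato Selmer group of $V^{\psi\chi}_{g,h}$ vanishes at every coefficient prime satisfying the hypotheses of that theorem. When $F=\Q$ and $p$ splits in $K$, the values $L(\chi)$ can also be studied through $p$-adic interpolation. The main point of Theorem~\ref{thmA} lies in the other cases, and above all in the non-split primes, where the dominant form $\pi(\psi\chi)$ is supercuspidal at $\fp$ for large $c(\chi)$.
\end{remark}

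The proof starts from the fact that a theta series of $K$ is a sum of products $\theta_1\theta_2$ of theta series in one variable. A triple product period is therefore an inner product of two metaplectic forms $\varphi_1\theta_1$ and $\varphi_2\theta_2$. We construct a sequence of periods whose $n$-th term sees only the characters with $c(\chi)$ close to $n$. The discrete metaplectic spectrum contributes an almost periodic function of $n$, while the continuous spectrum contributes a function tending to $0$. If the sequence had arbitrarily long runs of zeros, the two contributions would have to vanish separately. Twisting by two auxiliary split primes then yields a vanishing statement for the density of the continuous spectrum. This is impossible, because that density is a product of adjoint $L$-functions.

Expanding one period in two ways is the method of Reznikov \cite{Rez}. For Maass forms of level one, and with $\Q\times\Q$ in place of $K$, an identity of the kind used here was found by Bir\'o \cite{Bir}. Products of two unary theta series were studied by Nelson \cite{Nel}. The exchange of a twist on one side for a level on the other is familiar from the reciprocity laws of Blomer--Khan \cite{BK}.

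When one of the two fixed forms is dominant, the metaplectic expansion is a finite sum and can be reduced modulo a prime. Let $K/\Q$ have discriminant $-D$. Let $g\in S_l(N_g,\chi_g)$ and $h\in S_{l-1}(N_h,\chi_g\eps)$ be newforms, with $l\geq2$. In \S\ref{ss:P} we define the algebraic period $P(\chi)$ as the coefficient of $g$ in the product of $h$ with the weight one theta series of $\chi$, for suitable test vectors. By Ichino's formula \cite{Ich}, $|P(\chi)|^2$ is the central value for this triple, up to local factors and normalization.

\begin{mainthm}\label{thmC}
Suppose that:
\begin{itemize}
\item[(a)] $p\nmid 2DN_gN_h$;
\item[(b)] if $l=2$, then $h$ is not dihedral;
\item[(c)] $L(\frac12,\pi_g^\vee\times\pi_h)\neq0$.
\end{itemize}
Then for every prime $\lambda\nmid p$ of $\overline\Q$ there is a constant $c_\lambda$ such that $\ord_\lambda P(\chi)\leq c_\lambda$ for a positive proportion of $\chi\in\cX$. If the residue characteristic of $\lambda$ lies outside a finite set, then $P(\chi)$ is a $\lambda$-adic unit for a positive proportion of $\chi\in\cX$.
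\end{mainthm}

Combined with the work of Darmon--Rotger \cite{DR}, this has a Diophantine consequence.

\begin{mainthm}\label{thmD}
Let $E/\Q$ be an elliptic curve. Let $\varrho$ be an irreducible non-dihedral two-dimensional Artin representation of determinant $\eps$, whose conductor $N_\varrho$ is prime to $N_E$. Suppose that $L(E,\varrho,1)\neq0$ and $p\nmid2N_EN_\varrho$. Then for a positive proportion of $\chi\in\cX$,
\[
L(E,\varrho\otimes\Ind_K^\Q\chi,1)\neq0\qquad\text{and}\qquad
\mathrm{Hom}_{G_\Q}\bigl(\varrho\otimes\Ind_K^\Q\chi,\;E(\overline\Q)\otimes\C\bigr)=0.
\]
\end{mainthm}

For ordinary $p$, Theorem~\ref{thmD} can also be obtained by $p$-adic interpolation, so its interest is at the supersingular primes. Interpolation says nothing about Theorem~\ref{thmC}, where $\lambda\nmid p$.

\begin{remark}
These results fall short of the full analogue of the Cornut--Vatsal theorem in three ways. We cannot prescribe the restriction of $\chi$ to the torsion subgroup of the ring class group of conductor $\fp^\infty$, so we do not obtain all but finitely many $\chi$. We do not treat balanced weights. Finally, unlike Theorems~\ref{thmA} and~\ref{thmB}, Theorems~\ref{thmC} and~\ref{thmD} need one nonzero value as input.
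\end{remark}

\part{The metaplectic expansion of triple product periods}

\section{Preliminaries}

Until the end of \S\ref{sec:AB} we assume the hypotheses of Theorem~\ref{thmA}.

\subsection{Notation}\label{ss:not}

Let $G=\SL_2$, with diagonal torus $A$ and upper and lower unipotent subgroups $N$ and $\overline N$. Put
\[
n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad a(t)=\diag(t,t^{-1}),\qquad \delta(x)=\diag(x,1).
\]
For a prime $v$ of $F$, let $\cO_v$ be the ring of integers of $F_v$, $\varpi_v$ a uniformizer and $q_v$ the size of the residue field.

The $\pi_i$ are tempered at every place \cite{Bla}. Call a prime \emph{good} if both $\pi_i$ are unramified there with Satake parameters $\alpha_i\neq\pm\beta_i$. By (a) and the Sato--Tate theorem \cite{BGG}, the good primes have natural density one. In particular they meet every ideal class.

Write $K=F(\tau)$ with $\tau^2=-d$, and let $\be$ be a nontrivial character of $F\backslash\A$. By the previous remark we may rescale $\tau$ and $\be$ so that there is a finite set $S\ni\fp$ of primes with the following properties:
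\begin{itemize}
\item outside $S$, the element $d$ is a unit, $\be$ has conductor $\cO_v$, and $K,\psi,\pi_1,\pi_2$ are unramified;
\item every $v\in S\smallsetminus\{\fp\}$ satisfies the local condition in (c).
\end{itemize}

\subsection{Weil representations}

Let $\widetilde G$ be the metaplectic double cover of $G$, and let $\widetilde A$ be the preimage of $A$, which is abelian. Put $d_1=1$ and $d_2=d$. Let $\omega_i$ be the Weil representation of $\widetilde G(\A)$ on $\cS(\A)$ attached to $\be$ and the form $d_ix^2$. If $\tilde a$ lifts $a(t)$, then
\[
\omega_i(n(b))\phi(x)=\be(bd_ix^2)\phi(x),\qquad \omega_i(\tilde a)\phi(x)=\gamma_i(\tilde a)|t|^{1/2}\phi(tx).
\]
Here $\gamma_i$ is a genuine unitary character of $\widetilde A(\A)$. It is trivial on $A(F)$ and invariant under the Weyl group, and $\gamma_1\gamma_2(\tilde a)=\eps(t)$. We put $\gamma=\gamma_1$.

In the coordinates $x+y\tau$, the product $\omega=\omega_1\otimes\omega_2$ is the Weil representation of $G(\A)$ on $\cS(\A_K)$ attached to the norm form. The associated theta series satisfy
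\begin{equation}\label{eq:theta}
\theta_{\phi_1\otimes\phi_2}=\theta_{\phi_1}\theta_{\phi_2}.
\end{equation}
Set
\[
V_i=\pi_i\otimes\omega_i,\qquad V=\pi_1\otimes\pi_2\otimes\cS(\A_K),
\]
and use the same notation locally. All the vectors chosen below lie in the algebraic tensor product $V_1\otimes V_2$.

\subsection{Periods and central values}

For $\bv=\varphi_1\otimes\varphi_2\otimes\Phi\in V$ put
\[
\cP(\bv)=\int_{G(F)\backslash G(\A)}\varphi_1(g)\varphi_2(g)\theta_\Phi(g)\,dg.
\]
Let $z\in\A_K^\times$ act on $V$ by
\[
r(z)\bv=\psi(z)|\Nm z|^{1/2}\;\pi_1(\delta(\Nm z))\varphi_1\otimes\pi_2(\delta(\Nm z))\varphi_2\otimes\Phi(z\,\cdot\,).
\]
This action is a product of local ones. It conjugates the action of $g\in G(\A)$ into that of $\delta(\Nm z)g\delta(\Nm z)^{-1}$. The norm one subgroup $K^1$ acts through the factor $\Phi$ only.

Call a local vector at a place $v\neq\fp$ \emph{admissible} if it is fixed by $r(\cO_{K,v}^\times)$ when $v$ is finite, and by $r(K_v^1)$ when $v$ is real.

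\begin{lemma}\label{lem:period}
Let $\bv=\otimes\bv_v$ be admissible at all $v\neq\fp$, and suppose that $\cP(\bv)\neq0$. Then there exist $\chi\in\cX$ with $L(\chi)\neq0$ and a linear form $\Lambda$ on $V_\fp$ such that
\[
\Lambda(\bv_\fp)\neq0,\qquad \Lambda\circ r(z)=\chi(z)^{-1}\Lambda\quad(z\in K_\fp^\times).
\]
\end{lemma}

\begin{proof}
The function $z\mapsto\cP(r(z)\bv)$ is invariant under $K^\times$, by conjugating the variable of integration by $\delta(\Nm z)\in\GL_2(F)$. It is invariant under $\A^\times$, because the condition on $\psi|_{\A^\times}$ says that $r(t)$ is the action of $a(t)$. By admissibility it is therefore a function on a ring class group of $\fp$-power conductor. Hence
\[
\cP_\chi(\bv):=\int_{K^\times\A^\times\backslash\A_K^\times}\chi(z)\,\cP(r(z)\bv)\,dz\neq0
\]
for some $\chi\in\cX$. Let $\Lambda$ be $\cP_\chi$ with the components away from $\fp$ held fixed.

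The integration over $K^1(F)\backslash K^1(\A)$ turns the theta series into a form in $\pi(\psi\chi)$, supported on the subgroup of $\GL_2(\A)$ where $\eps\circ\det=1$; see \cite[\S13]{HK1}. Thus $\cP_\chi(\bv)$ is a multiple of the integral over $\A^\times\GL_2(F)\backslash\GL_2(\A)$ of a product of forms in $\pi_1$, $\pi_2$ and $\pi(\psi\chi)$. By Jacquet's conjecture, proved in \cite{HK2}, such an integral can be nonzero only if $L(\chi)\neq0$.
\end{proof}

\section{Local weights}\label{sec:local}

In this section $v$ is a place of $F$, which we mostly drop from the notation.

\subsection{Definition}

Let $\eta$ be a unitary character of $F_v^\times$, and let $I(\eta)$ be the normalized induction to $\widetilde G$ of the character $\gamma\eta$ of $\widetilde A$. For $u_i=\varphi_i\otimes\phi_i\in V_i$, let $W_i$ be the Whittaker function of $\varphi_i$ for the character $b\mapsto\be(-d_ib)$, and put
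\[
A_i(g)=W_i(g)\cdot\omega_i(g)\phi_i(1).
\]
This is a function on $N\backslash\widetilde G$. Along the torus it is $O(|t|^{3/2-\epsilon})$ as $t\to0$, by temperedness, and it decays rapidly as $t\to\infty$. The absolutely convergent integrals
\[
Z_1(\eta,u_1)(g)=\int_{F_v^\times}\frac{A_1(\tilde ag)}{\gamma\eta(\tilde a)}\,\frac{d^\times t}{|t|},\qquad
Z_2(\eta,u_2)(g)=\int_{F_v^\times}A_2(\tilde ag)\,\gamma\eta(\tilde a)\,\frac{d^\times t}{|t|}
\]
define equivariant maps $V_1\to I(\eta)$ and $V_2\to I(\eta)^\vee$. The \emph{local weight} is the linear form on $V_1\otimes V_2$ given by
\[
w_v(\eta,u_1\otimes u_2)=\langle Z_1(\eta,u_1),Z_2(\eta,u_2)\rangle .
\]
For finite $v$, the function $w_v(\eta|\cdot|^s,\bv)$ is rational in $q_v^{-s}$, by the usual asymptotics of Whittaker functions.

Unfolding the definition of $Z_2$ gives, for $\bv=\varphi_1\otimes\varphi_2\otimes\Phi$,
\begin{equation}\label{eq:B}
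w_v(\eta,\bv)=\int_{F_v^\times}\frac{B(y)\,d^\times y}{\eta(y)|y|^{1/2}},\qquad
B(y)=\int_{N\backslash G}W_1(a(y)g)\,W_2(g)\,\omega(g)\Phi(y+\tau)\,dg.
\end{equation}
If $\bv$ is fixed by a compact subgroup $K'$ with $G=NAK'$, then up to a positive constant
\begin{equation}\label{eq:B2}
B(y)=\int_{F_v^\times}W_1(a(yt))\,W_2(a(t))\,\Phi(yt+t\tau)\,\eps(t)\,\frac{d^\times t}{|t|}.
\end{equation}

\subsection{The tame relation}

For $v\notin S$, let $\bv_v^0$ be the product of the normalized spherical vectors and the characteristic function of $\cO_{K,v}$. It is admissible and fixed by $G(\cO_v)$. We give $G(\cO_v)$ and $\cO_v^\times$ volume one. Let $\Pi_i$ be the adjoint lift of $\pi_i$ to $\GL_3$, which is cuspidal by (a) and \cite{GJ}.

\begin{lemma}\label{lem:tame}
Let $v\notin S$. The weights below vanish if $\eta$ is ramified. For unramified $\eta$:
\begin{enumerate}
\item[(i)] We have
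\[
w_v(\eta,\bv^0_v)=\mathcal L_v(\eta):=\frac{L_v(\frac12,\Pi_1\otimes\eta^{-1})\,L_v(\frac12,\Pi_2\otimes\eta\eps)}{L_v(1,\eta^{-2})\,L_v(1,\eta^2)}.
\]
\item[(ii)] Suppose that $v$ is good and splits in $K$, and put $\bv_v^1=r((\varpi_v,1))\bv_v^0$. Then $\bv^1_v$ is admissible, and there is a constant $c_v\neq0$ such that
\[
w_v(\eta,\bv^1_v)=c_v\,\rho_v(\eta)\,\mathcal L_v(\eta),\qquad \rho_v(\eta)=\bigl|1+\eta(\varpi_v)q_v^{-1/2}\bigr|^{-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use \eqref{eq:B2}, with $K'=G(\cO_v)$ in (i) and with its conjugate by $\delta(\varpi)$ in (ii). In both cases the Whittaker functions vanish unless $yt$ and $t$ are integral, and $\Phi(yt+t\tau)$ is constant on that set. So the weight is a product of two integrals, in $yt$ and in $t$. The first vanishes if $\eta$ is ramified.

Let $\eta$ be unramified. Put $X_1=\eta(\varpi)^{-1}q^{-1/2}$, $X_2=\eta\eps(\varpi)q^{-1/2}$, and $\lambda_i(j)=\sum_{a+b=j}\alpha_i^a\beta_i^b$. In case (i) the two integrals are
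\[
\sum_{n\geq0}\frac{\lambda_i(2n)}{(\alpha_i\beta_i)^n}X_i^n=\frac{1+X_i}{(1-\alpha_i\beta_i^{-1}X_i)(1-\alpha_i^{-1}\beta_iX_i)}\qquad(i=1,2),
\]
and their product is $\mathcal L_v(\eta)$. In case (ii) they are nonzero constants times
\[
\sum_{n\geq0}\frac{\lambda_i(2n+1)}{(\alpha_i\beta_i)^n}X_i^n=\frac{\alpha_i+\beta_i}{(1-\alpha_i\beta_i^{-1}X_i)(1-\alpha_i^{-1}\beta_iX_i)}.
\]
Since $\alpha_i+\beta_i\neq0$ and $X_1=\overline X_2$, this proves (ii).
\end{proof}

\subsection{Ramified places}

\begin{lemma}\label{lem:bad}
For $v\in S\smallsetminus\{\fp\}$ there exist an admissible vector $\bv_v$ and a unitary character $\eta$ with $w_v(\eta,\bv_v)\neq0$.
\end{lemma}

\begin{proof}
By Fourier inversion it suffices to make $B$ nonzero on an open set. The substitution $g\mapsto a(y)^{-1}g$ in \eqref{eq:B} exchanges the roles of the two indices, replacing $y+\tau$ by $1+y^{-1}\tau$. We may therefore treat only the case $\pi_1=\pi(\mu,\mu')$, where $\nu=\mu/\mu'$ satisfies $\nu^2\neq1$.

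For $t$ small and $k\in G(\cO_v)$ we have
\[
W_1(a(t)k)=|t|\bigl(\nu(t)f(k)+\nu(t)^{-1}f'(k)\bigr),
\]
where $f$ and $f'$ are the images of $\varphi_1$ under isomorphisms of $\pi_1$ with $\Ind(\mu,\mu')$ and $\Ind(\mu',\mu)$. The function $W_2(a(t)k)$ vanishes for large $t$. Hence for all small $y$,
\[
B(y)=|y|\bigl(\nu(y)\Psi(f)+\nu(y)^{-1}\Psi(f')\bigr),\qquad
\Psi(f)=\int_{N\backslash G}f(g)W_2(g)\,\omega(g)\Phi(\tau)\,dg.
\]
As $\nu\neq\nu^{-1}$, it is enough to arrange that $\Psi(f)\neq0$.

Take $W_2(\delta(x))$ to be the characteristic function of $\cO_v^\times$. Take $\Phi$ supported on $\tau\cO_{K,v}^\times$, with $\Phi(\tau z)=\psi(z)^{-1}\mu(\Nm z)^{-1}$. Choose $j$ so large that $\overline N(\varpi^j\cO_v)$ fixes both. Finally let $f$ be supported on the product of the Borel subgroup with $\overline N(\varpi^j\cO_v)$, and equal to $1$ on the latter group.

For a unit $u$, the element $\delta(u)$ multiplies $f$ by $\mu(u)$ and fixes $W_2$. So the resulting vector is admissible. Integrating over the big cell, we find that $\Psi(f)$ is a positive multiple of
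\[
\int_{\cO_v^\times}\nu(t)\,\xi_2(t)^{-1}\,\eps(t)\psi(t)^{-1}\mu(t)^{-2}\,d^\times t .
\]
The integrand equals $1$, because $\nu\mu^{-2}=\xi_1^{-1}$.
\end{proof}

\subsection{Real places}

\begin{lemma}\label{lem:real}
For real $v$ there exist an admissible vector $\bv_v$, a sign $\pm$, and a function $M\not\equiv0$ holomorphic near the imaginary axis, such that
\[
w_v(\sgn^e|\cdot|^s,\bv_v)=M(s)\bigl(1+(-1)^e\exp(\pm\pi i(s+\tfrac12))\bigr)\qquad(e=0,1).
\]
\end{lemma}

\begin{proof}
By (b) and the condition on central characters, $k=l+m+2b$ with $b\in\Z_{\geq0}$. Write $\be(x)=\exp(2\pi icx)$. The vector $\Phi(z)=\bar z^{\,k-1}\exp(-2\pi|c|\Nm z)$ has weight $k\sgn c$. Choose $\varphi_1$ and $\varphi_2$ of weights $-l\sgn c$ and $-(m+2b)\sgn c$. Then
\[
W_1(a(t))=t^l\exp(-2\pi|c|t^2),\qquad W_2(a(t))=t^mQ(t^2)\exp(-2\pi|c|dt^2),
\]
where $Q$ is a polynomial of degree exactly $b$. The vector $\varphi_1\otimes\varphi_2\otimes\Phi$ is admissible and fixed by $\mathrm{SO}(2)$. By \eqref{eq:B2},
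\[
B(y)=y^l(y-\tau)^{k-1}\sum_{j=0}^b\frac{c_j}{(y^2+d)^{k-1-b+j}}
=\frac{y^l}{(y+\tau)^{k-1}}\sum_{j=0}^bc_j(y^2+d)^{b-j},
\]
with $c_b\neq0$. This is a nonzero rational function. It vanishes at $0$ and at $\infty$, and its only pole is at $-\tau$. Put
\[
M(s)=\int_0^\infty B(y)\,y^{-s-1/2}\,d^\times y .
\]
Rotating the contour through the half-plane that does not contain the pole shows that the same integral with $B(-y)$ equals $\exp(\pm\pi i(s+\frac12))M(s)$.
\end{proof}

\section{The spectral expansion}

For $u_i=\varphi_i\otimes\phi_i$ in the global space $V_i$, put $f_{u_i}=\varphi_i\theta_{\phi_i}$. This is a smooth, rapidly decreasing, genuine function on $G(F)\backslash\widetilde G(\A)$. By \eqref{eq:theta},
\[
\cP(u_1\otimes u_2)=\langle f_{u_1},\overline{f_{u_2}}\rangle_{L^2}.
\]
Let $\cP^{\rm disc}$ be the part of this inner product that comes from the discrete spectrum, including the residual spectrum. Extend it linearly to $V_1\otimes V_2$.

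\begin{proposition}\label{prop:spec}
Let $\bv=\otimes\bv_v\in V_1\otimes V_2$, and let $S'\supset S$ be a finite set of places, containing the real ones, outside which $\bv_v=\bv_v^0$. For a suitable Haar measure on the group of unitary characters $\eta$ of $F^\times\backslash\A^\times$,
\[
\cP(\bv)=\cP^{\rm disc}(\bv)+\int H(\eta,\bv)\,d\eta .
\]
The function $H(\cdot,\bv)$ is continuous, integrable, and invariant under $\eta\mapsto\eta^{-1}$. It is given by
\[
H(\eta,\bv)=\mathcal L^{S'}(\eta)\prod_{v\in S'}w_v(\eta_v,\bv_v),
\]
where $\mathcal L^{S'}$ is the quotient of partial $L$-functions with local factors $\mathcal L_v$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:tame}(i) we may enlarge $S'$ to contain the primes above $2$. By linearity we may assume $\bv=u_1\otimes u_2$ with each $u_i$ factorizable.

We apply the spectral decomposition for $\widetilde G$ (\cite{Gel}, \cite{MW}). It expresses the continuous part of the inner product as the integral of
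\[
H(\eta)=\langle \hat f_1(\eta),\hat f_2(\eta)\rangle .
\]
Here $\hat f_1(\eta)\in I(\eta)$ and $\hat f_2(\eta)\in I(\eta)^\vee$ are obtained by integrating $f_{u_1}$ and $f_{u_2}$ against unitary Eisenstein series. The Plancherel formula and the Cauchy--Schwarz inequality show that $H$ is integrable. Since $\gamma$ is Weyl invariant, the intertwining operator in the functional equation is a unitary map $I(\eta)\to I(\eta^{-1})$. This gives $H(\eta)=H(\eta^{-1})$.

By unfolding, $\hat f_i$ is the analytic continuation of the Mellin transform of the constant term of $f_{u_i}$. Multiplying the Fourier expansions of $\varphi_i$ and $\theta_{\phi_i}$, we find that this constant term is
\[
\sum_{x\in F^\times}A_i(a(x)g),\qquad A_i=\prod_vA_{i,v}.
\]
Hence $\hat f_i(\eta)=\otimes_vZ_i(\eta_v,u_{i,v})$ in the range of convergence of the Eisenstein series. For $v\notin S'$ the vector $Z_i(\eta_v,u_{i,v})$ is spherical, and its value at $1$ is the $i$-th series in the proof of Lemma~\ref{lem:tame}(i). The formula follows by analytic continuation.
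\end{proof}

\section{Test vectors at $\fp$}\label{sec:wild}

In this section everything is local at $\fp$, and $q=q_\fp$. Fix a lift $\tilde a$ of $a(\varpi)$, and put $\beta(\eta)=\gamma(\tilde a)\eta(\varpi)$. Let $\eta_0$ be a character of $\cO_\fp^\times$. A vector has \emph{type $\eta_0$} if $\widetilde A(\cO_\fp)$ acts on it by $\gamma\eta_0$.

We use the following standard facts about the principal series of $\widetilde G$ (\cite{Gel}, \cite{Wal}). The representation $I(\eta)$ is irreducible unless $\eta^2=|\cdot|^{\pm1}$. Its normalized Jacquet module has exponents $\gamma\eta$ and $\gamma\eta^{-1}$. If $\eta^2$ is ramified, then $I(\eta)$ is unitarizable only when $\eta$ is unitary.

\begin{lemma}\label{lem:jacquet}
Suppose $\eta_0^2\neq1$, and let $J\subset\widetilde G$ be a compact open subgroup. There is an integer $n_0$ with the following property. Let $\sigma$ be an irreducible genuine unitary representation, let $f\in\sigma^J$ have type $\eta_0$, let $f'\in(\sigma^\vee)^J$, and let $n\geq n_0$.

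If $\sigma\cong I(\eta)$ for a unitary $\eta$ extending $\eta_0$, then
\[
q^n\langle\sigma(\tilde a^n)f,f'\rangle=\beta(\eta)^n\langle f,f'\rangle_N,
\]
where $\langle\,,\rangle_N$ is Casselman's perfect pairing between $\sigma_N$ and $(\sigma^\vee)_{\overline N}$. For all other $\sigma$ the left-hand side is zero.
\end{lemma}

\begin{proof}
We use results of \cite[\S4]{Cas} and \cite{Ber}, whose proofs apply to finite central extensions. Shrink $J$ to a lift of a principal congruence subgroup normalized by $\widetilde A(\cO_\fp)$, and let $e_J$ be its idempotent. The operator $U=q\,e_J\sigma(\tilde a)$ on $\sigma^J$ satisfies $U^n=q^ne_J\sigma(\tilde a^n)$. The map $\sigma^J\to\sigma_N$ carries $U$ to the normalized action of $\tilde a$, and $U$ is nilpotent on its kernel. By uniform admissibility, $\dim\sigma^J\leq n_0$ for some $n_0$ independent of $\sigma$. So $U^{n_0}$ kills that kernel.

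If $f$ has zero image in $\sigma_N$, we are done. Otherwise, by Frobenius reciprocity, $\sigma$ embeds in some $I(\eta)$ with $\eta$ extending $\eta_0$. By the facts above, $\sigma=I(\eta)$ with $\eta$ unitary, and the part of type $\eta_0$ of $\sigma_N$ is a line on which $\tilde a$ acts by $\beta(\eta)$. Thus $U^nf=\beta(\eta)^{n-n_0}U^{n_0}f$ for $n\geq n_0$. The defining property of Casselman's pairing gives the stated formula for large $n$, and hence for all $n\geq n_0$.
\end{proof}

\begin{proposition}\label{prop:wild}
There exist a character $\eta_0$ with $\eta_0^4\neq1$, a vector $u_1\in V_1$ of type $\eta_0$, a vector $u_2\in V_2$, and a constant $C$, such that for all large $n$ the vector
\[
\bu_n=q^n\,(\tilde a^nu_1)\otimes u_2
\]
has the following properties.
\begin{enumerate}
\item[(i)] The weight $w_\fp(\eta,\bu_n)$ vanishes unless $\eta$ extends $\eta_0$ or $\eta_0^{-1}$. If $\eta$ extends $\eta_0$, it equals $\beta(\eta)^nw_0(\eta)$, where $w_0$ is a nonzero rational function of $\eta(\varpi)$.
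\item[(ii)] Let $\chi\in\cX$, and let $\Lambda$ be a linear form with $\Lambda\circ r(z)=\chi(z)^{-1}\Lambda$ for all $z\in K_\fp^\times$. If $\Lambda(\bu_n)\neq0$, then $|c(\chi)-n|\leq C$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Jacquet module $(\pi_2)_{\overline N}$ has dimension at most two. So we can choose $\eta_0$ with $\eta_0^4\neq1$ such that the character $\eps\eta_0^{-1}$ of $A(\cO_\fp)$ does not occur in it. Let $u_1=\varphi_1\otimes\phi_1$, where $W_1(\delta(x))$ is the characteristic function of $\cO_\fp^\times$, and $\phi_1$ is $\xi_1\eta_0$ on $\cO_\fp^\times$ and zero elsewhere. Then $u_1$ has type $\eta_0$.

Fix a unitary $\eta$ extending $\eta_0$. We have $Z_1(\eta,u_1)(1)\neq0$, so $Z_1(\eta,u_1)$ has nonzero image in $I(\eta)_N$. The same choice of data shows that $Z_2(\eta,\cdot)$ is nonzero, so it is surjective by irreducibility. Therefore
\[
\Lambda_0(u)=\langle Z_1(\eta,u_1),Z_2(\eta,u)\rangle_N
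\]
is a nonzero $\overline N$-invariant linear form on $V_2$. It transforms under $\widetilde A(\cO_\fp)$ by $(\gamma\eta_0)^{-1}$.

Let $\cS_0\subset\cS(F_\fp)$ be the kernel of the linear form $\phi\mapsto\int\phi$. This form is $\overline N$-invariant and transforms under $\widetilde A(\cO_\fp)$ by $\gamma_2$. If $\Lambda_0$ vanished on $\pi_2\otimes\cS_0$, it would give a nonzero linear form on $(\pi_2)_{\overline N}$ transforming by $\eps\eta_0^{-1}$, which we have excluded. So there is $u_2\in\pi_2\otimes\cS_0$ with $\Lambda_0(u_2)\neq0$. Part (i) now follows from Lemma~\ref{lem:jacquet}.

For (ii), note that $\bu_n$ is a finite sum of tensors whose Schwartz functions have the form
\[
\Phi_n(x+y\tau)=\phi_1(\varpi^nx)\,\phi_2(y),
\]
with $\phi_2$ in a finite subset of $\cS_0$ independent of $n$. Choose $C_0$ so that each $\phi_2$ is supported on $\fp^{-C_0}$ and invariant under $\fp^{C_0}$. For large $j$, the elements
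\[
z(u)=\sqrt{1-du^2}+u\tau,\qquad u\in\fp^j,
\]
form a subgroup $K^1_j$ of $K^1_\fp$, whose Haar measure is the additive measure in $u$.

Let $x+y\tau$ lie in the support of $\Phi_n$, so that $|x|=q^n$. For $n$ large and $u\in\fp^{n-C_0}$ we have
\[
\Phi_n\bigl(z(u)(x+y\tau)\bigr)=\phi_1(\varpi^nx)\,\phi_2(y+ux).
\]
Hence $\Phi_n$ is fixed by $K^1_{n+C_0}$, and its average over $K^1_{n-C_0}$ is zero. For large $n$ the character $\psi$ is trivial on these groups, so the same holds for $\bu_n$ under the action $r$.

If $\Lambda(\bu_n)\neq0$, it follows that $\chi$ is trivial on $K^1_{n+C_0}$ and nontrivial on $K^1_{n-C_0}$. Finally, the image of $K_j^1$ in $K_\fp^\times/F_\fp^\times$ is that of the units of the order $\cO_\fp+\fp^j\tau$. The conductor of this order is $\fp^{j+e}$ with $e$ independent of $j$. This proves (ii).
\end{proof}

\part{Arithmetic applications}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}\label{sec:AB}

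Let $\bv^\fp$ be the product of the vectors of Lemmas~\ref{lem:bad} and~\ref{lem:real} with the $\bv_v^0$ for $v\notin S$. Put
\[
H_n(\eta)=H(\eta,\bu_n\otimes\bv^\fp).
\]
Let $\eta^\circ$ be the following character of $\prod_{v\nmid\infty}\cO_v^\times$. At $\fp$ it is $\eta_0$. At the other primes of $S$ it is the restriction of the character given by Lemma~\ref{lem:bad}. Outside $S$ it is trivial. This compact group embeds in $F^\times\backslash\A^\times$, so $\eta^\circ$ extends to a unitary Hecke character.

Let $\eta$ be any such extension, and put $\eta_s=\eta|\cdot|^s$. For large $n$, each factor in the formula of Proposition~\ref{prop:spec} for $H_n(\eta_s)$ is meromorphic near the imaginary axis and is not identically zero. Therefore
\begin{equation}\label{eq:nonzero}
s\mapsto H_n(\eta_s)\quad\text{is not identically zero on }i\mathbb R.
\end{equation}

Suppose that Theorem~\ref{thmA} is false. Let $\cT$ be the set of large $n$ such that $L(\chi)=0$ for all $\chi\in\cX$ with $|c(\chi)-n|\leq C$. Here ``large'' means that Proposition~\ref{prop:wild} applies, and that Lemma~\ref{lem:jacquet} applies for a group $J$ fixing $u_1$ and $u_2$. By assumption $\cT$ contains arbitrarily long intervals.

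\subsection{Removing the discrete spectrum}

Call a prime $\fl\notin S$ \emph{auxiliary} if it is good and splits in $K$.

\begin{lemma}\label{lem:disc}
For every finite set $I$ of auxiliary primes and every $n\in\cT$,
\[
\int H_n(\eta)\prod_{\fl\in I}\rho_\fl(\eta)\,d\eta=0 .
\]
\end{lemma}

\begin{proof}
Let $\bv_I^\fp$ be obtained from $\bv^\fp$ by replacing $\bv_\fl^0$ with $\bv_\fl^1$ for $\fl\in I$. Write
\[
\cP(\bu_n\otimes\bv_I^\fp)=a_n+b_n,
\]
where $a_n$ is the discrete part. By Lemma~\ref{lem:tame}, $b_n$ is a nonzero constant times the integral in the statement. By Lemma~\ref{lem:period} and Proposition~\ref{prop:wild}(ii), $a_n+b_n=0$ for $n\in\cT$.

By Proposition~\ref{prop:wild}(i) and the symmetry $\eta\mapsto\eta^{-1}$, the number $b_n$ is the integral of $\beta(\eta)^n$ against a fixed integrable function. The powers $\varpi_\fp^n$ tend to infinity in the id\`ele class group, so $b_n\to0$ by the Riemann--Lebesgue lemma.

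Each irreducible summand of the discrete spectrum is isotypic under $\widetilde G(F_\fp)$. So Lemma~\ref{lem:jacquet} gives, for large $n$,
\[
a_n=\sum_{|\beta|=1}c_\beta\,\beta^n .
\]
The Cauchy--Schwarz inequality, applied at one value of $n$, shows that $\sum|c_\beta|<\infty$. Consequently the mean of $|a_n|^2$ over an interval tends to $\sum|c_\beta|^2$ as the length of the interval grows, uniformly in its position. On $\cT$ we have $a_n=-b_n\to0$. Hence all the $c_\beta$ vanish, and $b_n=0$ for $n\in\cT$.
\end{proof}

\subsection{Two auxiliary primes}

\begin{lemma}\label{lem:two}
For $n\in\cT$ and every $\eta$ we have $H_n(\eta)+H_n(\eta\eps)=0$.
\end{lemma}

\begin{proof}
The function $H_n$ is supported on the characters of $\mathcal C=F^\times\backslash\A^\times/U_0$, for some open subgroup $U_0$ of $\prod_{v\nmid\infty}\cO_v^\times$. We may assume that $\eps$ is trivial on $U_0$. The Fourier transform
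\[
\widehat H(y)=\int H_n(\eta)\,\eta(y)\,d\eta
\]
is continuous on $\mathcal C$, tends to zero at infinity, and satisfies $\widehat H(y^{-1})=\widehat H(y)$.

For an auxiliary prime $\fl$ we have, uniformly in $\eta$,
\[
q_\fl^{1/2}\bigl(1-\rho_\fl(\eta)\bigr)=\eta(\varpi_\fl)+\eta(\varpi_\fl)^{-1}+O(q_\fl^{-1/2}).
\]
Let $\fl\neq\fl'$ be auxiliary. Lemma~\ref{lem:disc}, applied to the four subsets of $\{\fl,\fl'\}$, shows that $H_n(1-\rho_\fl)(1-\rho_{\fl'})$ has integral zero. Hence
\begin{equation}\label{eq:two}
\widehat H(\varpi_\fl\varpi_{\fl'})+\widehat H(\varpi_\fl\varpi_{\fl'}^{-1})=O\bigl(q_\fl^{-1/2}+q_{\fl'}^{-1/2}\bigr).
\end{equation}

Let $y\in\mathcal C$ satisfy $\eps(y)=1$. For $X>0$ let $x_X$ be the id\`ele of absolute value $X^{-1}$ whose real components are equal and positive and whose finite components are $1$. By Hecke's equidistribution theorem, for any nonempty relatively compact open set $\Omega\subset\mathcal C$ there are $\gg X/\log X$ primes $\fl$ with $\varpi_\fl\in x_X\Omega$, as $X\to\infty$. All but $o(X/\log X)$ of them are good. They split in $K$ if $\Omega\subset\ker\eps$.

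Apply this to shrinking neighbourhoods of $y$ and of $1$. We obtain pairs of distinct auxiliary primes, with norms tending to infinity, such that $\varpi_\fl\varpi_{\fl'}^{-1}\to y$. The limit of \eqref{eq:two} is $\widehat H(y)=0$. Thus $(1+\eps)\widehat H=0$, and the lemma follows by Fourier inversion.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

Let $\eta$ extend $\eta^\circ$. We show that Lemma~\ref{lem:two} contradicts \eqref{eq:nonzero}.

\emph{Suppose that $\fp$ ramifies in $K$.} On $\cO_\fp^\times$ the character $\eps$ has order two. Since $\eta_0^4\neq1$, we have $\eta_0\eps\neq\eta_0^{\pm1}$ there. So $H_n(\eta_s\eps)=0$ by Proposition~\ref{prop:wild}(i). Lemma~\ref{lem:two} then gives $H_n(\eta_s)=0$ for all $s\in i\mathbb R$, a contradiction.

\emph{Suppose that $\fp$ is inert in $K$.} Then $\beta(\eta_s\eps)=-\beta(\eta_s)$. Applying Lemma~\ref{lem:two} to two consecutive elements $n,n+1$ of $\cT$, we get $H_n(\eta_s)\pm H_n(\eta_s\eps)=0$ for both signs. Again $H_n(\eta_s)=0$ for all $s\in i\mathbb R$.

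\emph{Suppose that $\fp$ splits in $K$.} Fix $n\in\cT$ and insert the formula of Proposition~\ref{prop:spec} into the identity $H_n(\eta_s)=-H_n(\eta_s\eps)$. The abelian $L$-functions cancel. Applying the functional equation to the two $L$-functions of $\Pi_1$, we obtain
\[
\mathcal E(s):=\frac{L^S(\frac12+s,\Pi_1\otimes\eta)\,L^S(\frac12+s,\Pi_2\otimes\eta\eps)}{L^S(\frac12+s,\Pi_1\otimes\eta\eps)\,L^S(\frac12+s,\Pi_2\otimes\eta)}=R_S(s)\,R_\infty(s).
\]
Here $L^S$ omits the factors at $S$ and at infinity, and $R_S$ is a product of rational functions of $q_v^{-s}$ for $v\in S$.

The factor $R_\infty$ is a rational function of $\exp(\pi is)$. For the ratio of the real weights this is Lemma~\ref{lem:real}. For the ratio of the gamma factors, note that the parameter of $\Pi_{1,v}$ is the sum of a character and an induced representation. Twisting by $\sgn$ changes only the character, and the resulting ratio is a constant times a tangent or a cotangent.

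On a vertical line far to the right, $\mathcal E/R_S$ is almost periodic, while $R_\infty$ has a limit in $\C\cup\{\infty\}$ as $\mathrm{Im}\,s\to+\infty$. So $R_\infty$ is constant. The Dirichlet series $\log\mathcal E(s)$ is therefore supported on powers of the rational primes below $S$. Write $a_i(\fl)$ for the Hecke eigenvalues of $\Pi_i$. For every other rational prime $\ell$ we get
\[
\sum_{q_\fl=\ell}\eta(\varpi_\fl)\bigl(1-\eps(\fl)\bigr)\bigl(a_1(\fl)-a_2(\fl)\bigr)=0 .
\]

This remains true when $\eta$ is multiplied by any unitary Hecke character unramified at all finite places. Such characters separate the classes of the $\varpi_\fl$. Hence $(1-\eps(\fl))(a_1(\fl)-a_2(\fl))=0$ for almost all primes $\fl$ of degree one.

Multiply by $a_1(\fl)q_\fl^{-s}$ and sum over $\fl$. By temperedness, the quotient
\[
\frac{L^S(s,\Pi_1\times\Pi_1)\,L^S(s,\Pi_1\times(\Pi_2\otimes\eps))}{L^S(s,\Pi_1\times(\Pi_1\otimes\eps))\,L^S(s,\Pi_1\times\Pi_2)}
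\]
then has neither a zero nor a pole at $s=1$. The $\Pi_i$ are self-dual with trivial central character, while $\Pi_i\otimes\eps$ has central character $\eps$. So the two twisted factors are regular and nonzero at $s=1$, and $L^S(s,\Pi_1\times\Pi_2)$ must have a pole there. Thus $\Pi_1\cong\Pi_2$. By \cite[Thm.~4.1.2]{Ram}, $\pi_2$ is a twist of $\pi_1$, contrary to (d). \qed

\subsection{Proof of Theorem~\ref{thmB}}

The inverse limit of the ring class groups of $p$-power conductor is the product of $\Z_p$ and a finite group. There are $O(p^n)$ characters with $c(\chi)\leq n$, and a character $\chi$ has order $\gg p^{c(\chi)}$.

Let $L_0$ be a number field containing the coefficients of the two newforms and the values of the algebraic Hecke character underlying $\psi$. By the algebraicity theorem of \cite{HK1}, the vanishing of $L(\chi)$ depends only on the $\mathrm{Gal}(\overline\Q/L_0)$-orbit of $\chi$. For $n\geq R$, Theorem~\ref{thmA} gives $\chi$ with $n-R\leq c(\chi)\leq n$ and $L(\chi)\neq0$. Its orbit has $\gg p^n$ elements. \qed

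\section{Proof of Theorems \ref{thmC} and \ref{thmD}}

We now assume the hypotheses of Theorem~\ref{thmC}. In this section $q=\exp(2\pi iz)$, and $U$ and $V$ are the operators
\[
U\sum a_nq^n=\sum a_{pn}q^n,\qquad V\sum a_nq^n=\sum a_nq^{pn}.
\]
They satisfy $U(f\cdot Vf')=Uf\cdot f'$.

\subsection{The algebraic periods}\label{ss:P}

The sum of the theta series of the ideal classes of $K$ is a weight one Eisenstein series $E_1$. It generates the irreducible representation $\pi(1,\eps)$. By (c) and the Rankin--Selberg integral \cite{Jac}, there are forms $\breve g$ and $\breve h$ in the old spaces of $g$ and $h$, and an integer $t\geq1$, such that
\[
\langle\breve h(z)E_1(tz),\breve g(z)\rangle\neq0 .
\]
We may take all these forms on $\Gamma_1(N_0)$ with $p\nmid N_0$. We may also assume that $\breve g$ and $\breve h$ have algebraic integer coefficients.

Let $\alpha$ be a root of the Hecke polynomial of $g$ at $p$. The $g$-isotypic part of $S_l(\Gamma_1(N_0)\cap\Gamma_0(p))$ consists of the forms $f+Vf'$, with $f$ and $f'$ $g$-isotypic of level $N_0$. Put
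\[
\Lambda(f+Vf')=\frac{\langle f+\alpha^{-1}f',\breve g\rangle}{\langle g,g\rangle},
\]
and let $\Lambda$ be zero on the other isotypic parts. This linear form is defined over a number field, and $\Lambda\circ U=\alpha\Lambda$. We extend it to the levels $\Gamma_1(N_0)\cap\Gamma_0(p^j)$ by $\Lambda(f)=\alpha^{-j}\Lambda(U^jf)$. For $\chi\in\cX$ define
\[
\theta_\chi=\sum_{(\mathfrak a,p)=1}\chi(\mathfrak a)\,q^{t\Nm\mathfrak a},\qquad P(\chi)=\Lambda(\breve h\,\theta_\chi).
\]

For large $j$ the form $U^j(\breve h\theta_\chi)$ has integral coefficients and lies in a fixed finite-dimensional space. Also $\alpha$ divides a power of $p$. So the $P(\chi)$ have a common denominator away from $p$. Moreover $P(\chi^\sigma)=P(\chi)^\sigma$ for all $\sigma$ fixing a suitable number field $L_0$.

\subsection{Linear recurrences}

Let $\cO_n$ be the order of conductor $p^n$ in $K$, and put $G_n=\mathrm{Pic}(\cO_n)$. For an integral ideal $\fb$ of $K$ prime to $p$, put
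\[
\Theta_n=\sum_{\beta\in\fb\cap\cO_n}q^{t\Nm\beta/\Nm\fb},\qquad y_n=\Lambda(\breve h\,\Theta_n).
\]
By the choice of test vectors, we can and do choose $\fb$ so that $y_0\neq0$.

For $n\geq1$ let $\Theta_n^*$ be the part of $\Theta_n$ with $p\nmid\Nm\beta$, and put $m_n=\Lambda(\breve h\,\Theta_n^*)$. Then
\begin{equation}\label{eq:mn}
\Theta_n=\Theta_n^*+V^2\Theta_{n-1},\qquad m_n=\frac{2}{\#G_n}\sum_{c(\chi)\leq n}\chi(\fb)P(\chi).
\end{equation}
By an \emph{exponential polynomial} with bases $\beta_i\neq0$ we mean a finite sum $\sum_iQ_i(n)\beta_i^n$, where the $Q_i$ are polynomials.

\begin{lemma}\label{lem:rec}
\begin{enumerate}
\item[(i)] For all $n\geq0$, the sequence $\alpha^{2n}y_n$ is an exponential polynomial whose bases have absolute value $p^{l-3/2}$.
\item[(ii)] For large $n$, the sequence $m_n$ is an exponential polynomial whose bases are algebraic and are units away from $p$.
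\end{enumerate}
\end{lemma}

\begin{proof}
Write $\beta=(x+y\sqrt{-D})/2$ with $x,y\in\Z$, and put $M=2\Nm\fb$. The condition $\beta\in\fb$ says that $(x,y)$ lies in a certain subset $\Sigma$ of $(\Z/M\Z)^2$. The further condition $\beta\in\cO_n$ says that $p^n\mid y$.

Substitute $q^{2M}$ for $q$ throughout, which commutes with $U$ and $V$. Then
\[
\Theta_n=\sum_{(a,b)\in\Sigma}\vartheta_a\cdot V^{2n}\vartheta'_{bp^{-n}},\qquad
\vartheta_a=\sum_{x\equiv a\,(M)}q^{tx^2},\quad \vartheta'_b=\sum_{y\equiv b\,(M)}q^{tDy^2}.
\]
Transport $\Lambda$ along the substitution, and extend it in any way to a linear form on $\C[[q]]$. We get
\begin{equation}\label{eq:rec}
\alpha^{2n}y_n=\Lambda\bigl(U^{2n}(\breve h\Theta_n)\bigr)=\sum_{(a,b)\in\Sigma}\Lambda\bigl(\vartheta'_{bp^{-n}}\cdot U^{2n}(\breve h\,\vartheta_a)\bigr).
\end{equation}
The factor $\vartheta'_{bp^{-n}}$ is periodic in $n$, so it only multiplies bases by roots of unity.

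The product $\breve h\vartheta_a$ is a cusp form of weight $l-\frac12$ and level prime to $p$. If $l=2$ it is orthogonal to the unary theta series of weight $\frac32$. Indeed, such an inner product is an integral of $\breve h$ against a theta series of an indefinite binary form, which vanishes because $h$ is cuspidal and not dihedral (see \cite{Nel}). Hence $\breve h\vartheta_a$ is a sum of $T_{p^2}$-eigenforms $f$, each with a character, whose Shimura lifts are cuspidal (\cite{Shi}, \cite{Cip}). By \cite[Thm.~1.7]{Shi}, the sequence $(U^{2n}f)_{n\geq0}$ satisfies the linear recurrence given by the Hecke polynomial at $p$ of a cusp form of weight $2l-2$. Part (i) follows from Deligne's theorem.

For $n\geq1$, formula \eqref{eq:rec} holds with $m_n$ in place of $y_n$ if we omit from $\vartheta_a$ the terms with $p\mid x$. The resulting cusp forms have level divisible by $p$, so they lie in a finite-dimensional space stable under $U^2$. By the main theorem of \cite{Shi}, each eigenvalue of $U^2$ on this space is an eigenvalue of $U$ on a space of modular forms of integral weight. By newform theory it is either zero or an algebraic integer dividing a power of $p$. This proves (ii).
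\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}

For $n\geq2$ we have $\#G_n=p\cdot\#G_{n-1}$. So \eqref{eq:mn} gives
\begin{equation}\label{eq:delta}
\Delta_n:=p\,m_n-m_{n-1}=\frac{2p}{\#G_n}\sum_{c(\chi)=n}\chi(\fb)P(\chi).
\end{equation}

We claim that $\Delta_n\neq0$ for infinitely many $n$. Otherwise $m_n=O(p^{-n})$. Iterating the first relation in \eqref{eq:mn} gives
\[
y_n=\sum_{j=0}^{n-1}\alpha^{-2j}\Lambda\bigl(U^{2j}\breve h\cdot\Theta^*_{n-j}\bigr)+\alpha^{-2n}\Lambda\bigl(U^{2n}\breve h\cdot\Theta_0\bigr).
\]
By the Ramanujan bounds for $g$ and $h$, the form $\alpha^{-2j}U^{2j}\breve h$ is a combination of $\breve h$ and $V\breve h$ with coefficients $O((j+1)p^{-j})$. Also $\Lambda(V\breve h\cdot\Theta_i^*)=0$ for all $i\geq1$, since $U$ kills this product. Hence $y_n=O(n^2p^{-n})$, that is,
\[
\alpha^{2n}y_n=O\bigl(n^2p^{(l-2)n}\bigr).
\]
An exponential polynomial whose bases all have absolute value $p^{l-3/2}$ can satisfy this bound only if it is zero. By Lemma~\ref{lem:rec}(i) we get $y_0=0$, a contradiction. This proves the claim.

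By Lemma~\ref{lem:rec}(ii) we can therefore fix $n_1$ such that $\Delta_{n_1}\neq0$ and $\Delta_n$ is an exponential polynomial for $n\geq n_1$. Its coefficients are algebraic, since its values and its bases are. Let $\lambda\nmid p$. The bases are $\lambda$-adic units, so there is $e\geq1$ with
\[
\ord_\lambda\Delta_n=\ord_\lambda\Delta_{n_1}\qquad\text{for all }n\in n_1+e\Z_{\geq0}.
\]
By \eqref{eq:delta}, for each such $n$ there is $\chi$ with $c(\chi)=n$ and
\[
\ord_\lambda P(\chi)\leq c_\lambda:=\ord_\lambda(\#G_1\cdot\Delta_{n_1}).
\]

The decomposition group of $\lambda$ over $L_0$ acts on $\mu_{p^\infty}$ through an open subgroup of $\Z_p^\times$. So $\chi$ has $\gg p^n$ conjugates under this group, and $P$ has the same valuation at all of them. Since $n$ runs through an arithmetic progression, this gives a positive proportion of $\cX$.

Outside a finite set of residue characteristics, $c_\lambda=0$ and all the $P(\chi)$ are $\lambda$-integral. This proves the last assertion. \qed

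\subsection{Proof of Theorem~\ref{thmD}}

Let $g$ be the newform of $E$. The representation $\varrho$ is odd, so it comes from a weight one newform $h$ by \cite{KW}. Theorem~\ref{thmC} applies, and shows that $P(\chi)\neq0$ for a positive proportion of $\chi$.

Discard the finitely many $\chi$ with $\chi^2=1$. For the others $\theta_\chi$ is a cusp form in $\pi(\chi)$, and $P(\chi)$ is the Petersson product of $\breve h\theta_\chi$ with a form in $\pi_g$. By \cite{HK2}, its non-vanishing implies $L(E,\varrho\otimes\Ind_K^\Q\chi,1)\neq0$.

The representations $\varrho$ and $\Ind_K^\Q\chi$ are odd, irreducible and two-dimensional. The product of their determinants is trivial, and their conductors are prime to $N_E$. Under these conditions, \cite[Thm.~A]{DR} states that the non-vanishing of the central value implies the vanishing of the corresponding part of the Mordell--Weil group. \qed

\end{document}
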